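\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ctr}{\mathbin{\lrcorner}}
\newcommand{\PSL}{{\rm PSL}(2,\R)}
\numberwithin{equation}{section}

\begin{document}

\title[Harmonic foliations and actions on the line and circle]{Harmonic foliations and
actions of K\"ahler and Sasakian groups on the line and the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Harmonic metrics relate flat vector bundles on a compact K\"ahler or Sasakian manifold to
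holomorphic objects. We develop such a theory for flat bundles whose fiber is the line or the
circle and whose holonomy consists of arbitrary homeomorphisms. We prove that the fundamental
group of a compact K\"ahler manifold acts nontrivially on the line if and only if its first
Betti number is positive. We prove a Bogomolov type inequality for the Euler class of a flat
circle bundle, and describe the case of equality. We also prove that every action on the circle
of a cocompact lattice in ${\rm Sp}(n,1)$, $n\geq 2$, or in $F_4^{-20}$ has finite image.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Corlette proved that a semi-simple flat vector bundle on a compact Riemannian manifold carries
a harmonic metric \cite{Co1}. On a K\"ahler manifold this metric is pluriharmonic, by a Bochner
formula going back to Siu \cite{Siu}, and so the flat bundle gives rise to a Higgs bundle. This
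is one direction of the Corlette--Simpson correspondence \cite{Sim}. Biswas and Kasuya
established the correspondence on compact Sasakian manifolds \cite{BK}. There one must first
show that the harmonic metric is invariant under the Reeb flow. These results place strong
restrictions on the linear representations of the fundamental group.

The simplest non-linear flat bundles have the line or the circle as fiber. Their holonomy is an
action of the fundamental group by homeomorphisms. Recall that a countable group is
left-orderable exactly when it acts faithfully on $\R$ preserving the orientation \cite{Gh2}.
Witte Morris proved that a finitely generated amenable group acting nontrivially in this way
surjects onto $\Z$ \cite{WM}. For lattices in simple Lie groups of rank at least two, Ghys
proved that every action on the circle has a finite orbit \cite{Gh1} (see also \cite{BM}), and
Deroin and Hurtado proved that these lattices are not left-orderable \cite{DH}. Those proofs use
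the rank in an essential way. Navas proved that a Kazhdan group acts on the circle through a
finite group if the action is of class $C^{1+\alpha}$ with $\alpha>1/2$ \cite{Na}. This covers
lattices in ${\rm Sp}(n,1)$ and $F_4^{-20}$. To our knowledge, the corresponding question for
their actions by homeomorphisms was open.

Our purpose is to extend the theory of harmonic metrics to these flat bundles, with no regularity
assumption on the holonomy. All actions below are by orientation preserving homeomorphisms. An
action $\rho$ on $\R$ is \emph{semi-conjugate} to $\rho'$ if there is a non-decreasing map
$j:\R\to\R$, unbounded above and below, with $j\circ\rho(\gamma)=\rho'(\gamma)\circ j$ for all
$\gamma$. For actions on the circle this definition is applied to the lifts.

Let $X$ be a compact connected K\"ahler manifold and $\Gamma=\pi_1(X)$. We say that an action
$\rho$ of $\Gamma$ \emph{comes from a curve} if there are a hyperbolic Riemann surface $\Sigma$,
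a homomorphism $r:\Gamma\to{\rm Aut}(\Sigma)$ with discrete cocompact image, and an
$r$-equivariant holomorphic surjection $\tX\to\Sigma$, such that $\rho(\ker r)$ is a cyclic
central subgroup of $\rho(\Gamma)$.

Our main result is the following (see Section \ref{s6.1}).

\begin{thm}\label{A}
The group $\Gamma$ acts nontrivially on $\R$ if and only if $b_1(X)>0$. Every action of $\Gamma$
on $\R$ without a global fixed point is semi-conjugate to an action by translations, or to an
action that comes from a curve.
\end{thm}

Thus a nontrivial left-orderable K\"ahler group surjects onto $\Z$. In particular, it does not
have Kazhdan's property (T). No cocompact lattice in ${\rm PU}(n,1)$ with $b_1=0$, such as the
fundamental group of a fake projective plane, is left-orderable.

For the circle we obtain an analog of the Bogomolov--Miyaoka inequality of \cite{BK} (see
Section \ref{s6.2}).

\begin{thm}\label{B}
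Let $\omega$ be a K\"ahler form on $X$, and let $n=\dim_\C X\geq 2$. The real Euler class $e$ of
any action $\rho$ of $\Gamma$ on the circle satisfies
\[
\int_X e^2\wedge\omega^{n-2}\,\geq\,0\,.
\]
If equality holds, then $\rho$ is semi-conjugate to an action $\rho'$ of one of the following
kinds.
\begin{enumerate}
\item $\rho'$ is an action by rotations.
\item $\rho'$ comes from a curve.
\item $\rho'$ factors through a continuous action of a finite central extension of $\PSL$. The
induced homomorphism $\Gamma\to\PSL$ has dense image and admits an equivariant holomorphic map
from $\tX$ onto the disc.
\end{enumerate}
\end{thm}

In case (3) the action is thus described by a Higgs bundle of rank two, up to twisting. The
inequality can be strict. The fundamental group of a Kodaira fibration acts on the circle at
infinity of the fiber. The Euler class is that of the vertical tangent bundle, and its square
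is three times the signature, which is positive. We do not classify the actions for which the
inequality is strict.

On a Sasakian manifold the role of the Euler class is played by the Reeb flow (see Section
\ref{s6.3}). Harmonic foliations, which replace harmonic metrics, are defined in Definition
\ref{def}.

\begin{thm}\label{C}
Let $M$ be a compact Sasakian manifold of dimension at least five, with Reeb field $\xi$.
\begin{enumerate}
\item For every harmonic foliation $(u_t)$ of $M$, the derivative $\xi u_t$ is a constant
$\lambda$ independent of $t$. If $\lambda=0$, then all $u_t$ are transversely pluriharmonic.
\item Suppose that $M$ is quasi-regular and $b_1(M)=0$. In every action of $\pi_1(M)$ on $\R$
without a global fixed point, the class of a generic Reeb orbit acts without fixed points.
\end{enumerate}
\end{thm}

Our Bochner formula needs only a parallel form. This gives the following (see Section \ref{s7}).

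\begin{thm}\label{D}
Let $\Gamma$ be a cocompact lattice in ${\rm Sp}(n,1)$, $n\geq 2$, or in $F_4^{-20}$. Then every
action of $\Gamma$ on $\R$ is trivial, and every action of $\Gamma$ on the circle has finite
image.
\end{thm}

Non-uniform lattices are not treated here.

Harmonic foliations are a continuous version of the harmonic actions of Deroin, Kleptsyn, Navas
and Parwani \cite{DKNP}, which are also the starting point of \cite{DH}. They are close to the
harmonic measures of Garnett \cite{Ga}, as used for circle bundles by Thurston \cite{Th}. The
use of parallel forms in a Bochner formula is due to Corlette \cite{Co2}. The usual Bochner
argument is not available for us, because there is no invariant transverse measure, and
integration by parts leaves terms of no definite sign. The new observation (Theorem
\ref{boch}) is that one further integration by parts, in the direction transverse to the leaves,
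cancels these terms.

\section{Sasakian manifolds, circle bundles and parallel forms}\label{s2}

We consider compact connected Riemannian manifolds $M$ with a unit Killing field $\xi$, dual
$1$-form $\eta$, and a basic form $\Phi$, of one of two types.
\begin{itemize}
\item[(S)] $M$ is Sasakian, $\xi$ is the Reeb field, and $\Phi=\omega=d\eta$ is the transverse
K\"ahler form. The metric is normalized as in \cite{BK}.
\item[(B)] $M\to X$ is a principal $\R/\Z$-bundle over a compact Riemannian manifold, $\eta$ is
a connection with harmonic curvature, and the metric is $g_X+\eta^2$. The form $\Phi$ is a
nonzero parallel form on $X$ satisfying \eqref{iso} below.
\end{itemize}
We compute with basic forms on the local orbit spaces of $\xi$. Thus $\nabla$ and $\delta$ denote
the transverse Levi-Civita connection and codifferential, and $(e_i)$ is a transverse
orthonormal frame. Vectors are identified with $1$-forms, and $\iota_i=\iota_{e_i}$. The orbits
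of $\xi$ are geodesics. Hence the divergence on $M$ of a basic horizontal vector field is its
transverse divergence.

We assume that there is a constant $c$ with
\begin{equation}\label{iso}
\la x\wedge\iota_y\Phi,\,\Phi\ra=c\,\la x,y\ra
\end{equation}
for all $1$-forms $x,y$. This holds for a K\"ahler form, with $c=1$. It also holds whenever the
holonomy is irreducible.

For a matrix $B$ put $B\Phi=\sum B_{ij}\,e_i\wedge\iota_j\Phi$. This comes from a Lie algebra
action on forms, in which $B^t$ is adjoint to $B$. By \eqref{iso},
$\la B\Phi,\Phi\ra=c\,{\rm tr}B$. For $S$ symmetric and $A$ skew-symmetric it follows that
\begin{equation}\label{orth}
2\la S\Phi,A\Phi\ra=\la [S,A]\Phi,\Phi\ra=0\,.
\end{equation}

For a $2$-form $\varepsilon$, let $\varepsilon\ctr$ be the adjoint of $\varepsilon\wedge$, and let
$A_\varepsilon$ be the matrix $\frac12\varepsilon(e_i,e_j)$. Define
\[
q(\varepsilon)=|\varepsilon\ctr\Phi|^2-c|\varepsilon|^2-|A_\varepsilon\Phi|^2 .
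\]
Put $b_\varepsilon(x,y)=\la x\wedge\Phi,\,\varepsilon\wedge\iota_y\Phi\ra$, and define a $2$-form
$L\varepsilon$ by
\[
\la L\varepsilon,x\wedge y\ra=\tfrac12\bigl(b_\varepsilon(x,y)-b_\varepsilon(y,x)\bigr).
\]

\begin{lemma}\label{alg}
\begin{enumerate}
\item $\la L\varepsilon,\varepsilon\ra=c|\varepsilon|^2-|\varepsilon\ctr\Phi|^2$.
\item If $\varepsilon$ is a constant multiple of $d\eta$, then $\delta(L\varepsilon)=0$ and
$\delta(A_\varepsilon\Phi)=0$.
\item Let $\Phi=\omega$ be a K\"ahler form in complex dimension $n\geq 2$. Then
\[
q(\varepsilon)\,\frac{\omega^n}{n!}=\frac{\varepsilon^2\wedge\omega^{n-2}}{(n-2)!}
-3\,|\varepsilon^{2,0}+\varepsilon^{0,2}|^2\,\frac{\omega^n}{n!}\,.
\]
A symmetric matrix $S$ satisfies $S\omega=0$ if and only if its $(1,1)$-part vanishes.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $b_\varepsilon(e_i,e_j)=c\,\varepsilon_{ij}+\la\Phi,\varepsilon\wedge\iota_i\iota_j\Phi\ra$
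and $\varepsilon\ctr=-\frac12\sum\varepsilon_{ij}\iota_i\iota_j$. Since
$\la L\varepsilon,\varepsilon\ra=\frac12\sum\varepsilon_{ij}b_\varepsilon(e_i,e_j)$, this gives (1).

In case (S) the forms in (2) are parallel. In case (B) they are harmonic, because parallel
bundle maps between forms commute with the Laplacian \cite{Ch}.

For (3), write $\varepsilon=\varepsilon^{1,1}+\varepsilon'$. Then
$\varepsilon\ctr\omega=\Lambda\varepsilon$ and $|A_\varepsilon\omega|=|\varepsilon'|$. The
Hodge--Riemann relations give
$\varepsilon^2\wedge\omega^{n-2}/(n-2)!=(|\Lambda\varepsilon|^2-|\varepsilon^{1,1}|^2
+|\varepsilon'|^2)\,\omega^n/n!$. Finally, $S\omega$ is the $2$-form corresponding to $SJ+JS$.
\end{proof}

\section{Harmonic foliations}

In this section $M$ is any compact connected Riemannian manifold, $\Gamma=\pi_1(M)$, and $x_0$ is
a base point of the universal cover $\tM$. We write $\Delta={\rm div}\,{\rm grad}$.

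\begin{definition}\label{def}
A \emph{harmonic foliation} of $M$ is a family $(u_t)_{t\in\R}$ of harmonic functions on $\tM$,
not all constant, with $u_t(x_0)=t$, such that
\begin{itemize}
\item their graphs partition $\tM\times\R$, and
\item the family is permuted by the deck transformations.
\end{itemize}
Its \emph{holonomy} is the action $\rho'$ on $\R$ defined by
$u_t\circ\gamma^{-1}=u_{\rho'(\gamma)t}$. The functions $u_t$ are called the \emph{leaves}.
\end{definition}

\begin{thm}\label{exist}
Every action of $\Gamma$ on $\R$ without a global fixed point is semi-conjugate to the holonomy
of a harmonic foliation.
\end{thm}

Theorem \ref{exist} will be proved after Proposition \ref{bound}.

\subsection{Integration over the leaves}\label{s3.1}

For the moment we allow $t$ to range over an open interval $J$, the graphs partitioning
$\tM\times J$. Since $\tM$ has bounded geometry, every positive harmonic function $v$ on it
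satisfies
\begin{equation}\label{har}
|\nabla^kv|\leq C_k\,v\,,\qquad k\geq 1\,.
\end{equation}
Apply this to $v=u_{t'}-u_t$ with $t<t'$. It shows that $t\mapsto u_t$ is locally Lipschitz into
$C^\infty_{\rm loc}$. By a normal families argument it is differentiable for almost all $t$.
The derivative
\[
h=h_t=\partial_tu_t
\]
is a positive harmonic function, so it also satisfies \eqref{har}. We write $u$ for $u_t$ and use
a dot for $\partial_t$.

The group $\Gamma$ acts on the parameter $t$ by locally bi-Lipschitz maps. Put
$W=(\tM\times J)/\Gamma$. We call $F(x,t)$ a \emph{density} if $F\,dt$ is $\Gamma$-invariant. For
example, $h$ is a density, and so is the $t$-derivative of an invariant function. A density has
an integral $\int_WF$ with respect to $dt\,d{\rm vol}$. The map $(x,t)\mapsto(x,s)$, where
$s=u_t(x)$, identifies $W$ with $M\times J$ and $h\,dt$ with $ds$.

We shall use two rules, for objects with compact support in $W$.
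\begin{itemize}
\item[(I)] If $V$ is a density valued vector field on $\tM$, smooth in $x$ with locally bounded
derivatives, then $\int_W{\rm div}\,V=0$.
\item[(II)] If $f$ is an invariant function that is locally Lipschitz in $t$, then
$\int_W\dot f=0$.
\end{itemize}
Rule (II) is clear. For (I), choose $\varphi\in C_c^\infty(\tM)$ with
$\sum_\gamma\varphi\circ\gamma=1$. Then
\[
\int_W{\rm div}\,V=\int_{\tM\times J}\varphi\,{\rm div}\,V
=-\int_{\tM\times J}V\varphi=-\int_WV\Bigl(\sum_\gamma\varphi\circ\gamma\Bigr)=0\,.
\]
This argument only requires that $V$ and ${\rm div}\,V$ be integrable.

For $s\in J$, let $\theta_s$ be the $1$-form on $M$ whose value at $x$ is the differential of the
leaf through $(x,s)$. By \eqref{har},
\begin{equation}\label{lip}
|\theta_s-\theta_{s'}|\leq C|s-s'|\,.
\end{equation}
The next statement is the counterpart of the area argument in \cite{DKNP}.

\begin{prop}\label{bound}
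The energy $D=\int_M|\theta_s|^2$ is positive and independent of $s$. Moreover $J=\R$, and for each
$k\geq1$ the derivatives $\nabla^ku_t$ are bounded uniformly in $x$ and $t$.
\end{prop}

\begin{proof}
Let $\chi\in C_c^\infty(J)$. Rule (I) for $\chi(u)h\nabla u$ and rule (II) for
$\frac12\chi(u)|du|^2$ give
\[
\int_W\bigl(\chi'h|du|^2+\chi\la dh,du\ra\bigr)=0
=\int_W\bigl(\tfrac12\chi'h|du|^2+\chi\la dh,du\ra\bigr).
\]
Hence $\int\chi'(s)D(s)\,ds=0$, and $D$ is constant. It is positive because some leaf is not
constant.

Suppose $J$ has a finite endpoint $s_0$. Applying \eqref{har} to $|s_0-u_t|$ gives
$|\theta_s|\leq C|s-s_0|$. Then $D=0$, which is impossible.

Fix $s$. Let $\mu$ be the maximum of $|\theta_s|$, attained at $x$, and let $u$ be the leaf through
$(x,s)$. By \eqref{lip}, $|du|\leq\mu+C|u-s|$. So $|u-s|\leq C\mu$ on the unit ball about $x$, and
$|\nabla^2u|\leq C\mu$ on a smaller ball. Using \eqref{lip} again, we get
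$|\theta_s(y)|\geq\mu-C\mu\,d(x,y)$ near $x$. Therefore $\mu^2\leq CD$. Elliptic estimates now
bound the higher derivatives.
\end{proof}

\subsection{Proof of Theorem \ref{exist}}

We write the given action as $t\mapsto\gamma t$. Fix a finite symmetric generating set
$\mathcal S$ of $\Gamma$. Fix also a closed ball $K$ about $x_0$ with $\Gamma K=\tM$, and an
interval $I=[a,b]$ whose interior contains $0$ and $\mathcal S\cdot0$. Every orbit is unbounded
in both directions. Hence the translates of the interior of $I$ cover $\R$.

With $\varphi\geq0$ as above, put $H(x,t)=\sum_\gamma\varphi(\gamma x)\,\gamma t$. This function is
continuous, $\Gamma$-invariant and increasing in $t$. Let $B_\tau$ be Brownian motion on $\tM$.
Let $U^R(x,t)$ be the probability, starting from $x$, that $H(B_\tau,t)$ enters $[R,\infty)$ before
it enters $(-\infty,-R]$. Then $U^R$ is $\Gamma$-invariant and non-decreasing in $t$. It is
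harmonic in $x$ wherever $|H|<R$.

We claim that $U^R(\cdot,0)$ is not constant on $K$ when $R$ is large. Starting from $0$, apply
at each step the generator that moves the current point furthest to the right. The resulting
sequence tends to $+\infty$, as there is no global fixed point. By invariance and monotonicity
of $H$, it gives a path from $x_0$ along which $H(\cdot,0)$ is bounded below and unbounded above.
There is a similar path for the other direction.

So for large $R$, Brownian motion from $x_0$ leaves $\{|H(\cdot,0)|<R\}$ on each side with
positive probability. On these two events the martingale $U^R(B_\tau,0)$ tends to $1$ and to $0$
respectively at the exit time. Thus $U^R(\cdot,0)$ is not constant on the component of this set
containing $K$. The claim follows by unique continuation.

Define
\[
N_R=U^R(x_0,b)-U^R(x_0,a)+{\rm osc}_K\,U^R(\cdot,0)>0\,,\qquad
w^R=\frac{U^R-U^R(x_0,0)}{N_R}\,.
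\]
By the Harnack inequality, $w^R(\cdot,b)-w^R(\cdot,a)$ is bounded on each compact set as
$R\to\infty$. A compact interval is covered by finitely many translates of $I$. Hence $w^R$ is
bounded on $K$ times any compact interval. By invariance, it is bounded on every compact subset
of $\tM\times\R$.

Let $Q\subset\R$ be a countable invariant set containing $0,a,b$. Along a subsequence,
$w^R(\cdot,t)$ converges locally uniformly to a harmonic function $w_t$ for each $t\in Q$. The
family $(w_t)$ is equivariant and non-decreasing, and
\[
(w_b-w_a)(x_0)+{\rm osc}_Kw_0=1\,.
\]
If the $w_t$ were all equal, they would be $\Gamma$-invariant and so constant. If they were all
constant, then $w_{\gamma t}=w_t$, and by monotonicity they would all be equal. The displayed
identity therefore rules out both possibilities.

Let $\mathcal C$ be the closure of $\{w_t\}$ under locally uniform convergence. By the maximum
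principle, two distinct elements of $\mathcal C$ are strictly ordered at every point. By Harnack's
theorem, their values at any given point form a closed subset of $\R$. Whenever two elements of
$\mathcal C$ have no element strictly between them, adjoin their convex combinations.

The supremum of this family is either $+\infty$ or a $\Gamma$-invariant harmonic function, that
is, a constant. The same holds for the infimum. Discard these constants if they occur. We
obtain a $\Gamma$-invariant family of harmonic functions, not all constant, whose graphs
partition $\tM\times J$ for an open interval $J$. By Proposition \ref{bound}, $J=\R$. The map
\[
j(t)=\sup\{w_{t'}(x_0): t'\in Q,\ t'\leq t\}
\]
is the required semi-conjugacy.\qed

\section{Harmonic foliations on Sasakian manifolds and circle bundles}

Now let $(M,\xi,\Phi)$ be as in Section \ref{s2}, and let $(u_t)$ be a harmonic foliation of $M$.
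We fix a non-negative $\psi\in C_c^\infty(\R)$ equal to $1$ near $0$, and use the cut-off functions
\begin{equation}\label{cut}
\psi_R(s)=\psi(s/R),\quad\chi=\psi_R^2,\qquad
\int\bigl((\psi_R')^2+|\chi''|\bigr)ds=O(1/R)\,.
\end{equation}

\subsection{The derivative along the flow}

The following replaces the Reeb invariance of harmonic metrics proved in \cite{BK}.

\begin{thm}\label{reeb}
There is a constant $\lambda$ such that $\xi u_t=\lambda$ for all $t$.
\end{thm}

\begin{proof}
The function $f=\xi u$ is invariant. It is harmonic in $x$, because $\xi$ is a Killing field.
Both $f$ and $df$ are bounded. Put $G=\chi(u)f^2$. Rule (I) for $h\nabla G-G\nabla h$ gives
\[
0=\int_Wh\,\Delta G=\int_Wh\bigl(2\chi|df|^2+4\chi'f\la du,df\ra+\chi''f^2|du|^2\bigr).
\]
By the Cauchy--Schwarz inequality and \eqref{cut}, $\int_W\chi h|df|^2=O(1/R)$. Hence
$\xi u_t=\lambda(t)$ is independent of $x$. The time $\tau$ flow of $\xi$ changes $u_t$ into
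$u_t+\tau\lambda(t)$. These functions are increasing in $t$ for every $\tau\in\R$, so $\lambda$ is
constant.
\end{proof}

It follows that $h$ and the $1$-form $\alpha=du-\lambda\eta$ are basic. They satisfy
\[
\delta\alpha=0,\qquad \dot\alpha=dh,\qquad d\alpha=\varepsilon:=-\lambda\,d\eta\,.
\]
Write $(\nabla_i\alpha_j)=S+A_\varepsilon$, where $S$ is symmetric and trace-free, and put
\[
\sigma=S\Phi\,.
\]
Regarding $|\sigma|^2$ as a function on $W=M\times\R$, define $E(s)=\int_M|\sigma|^2(x,s)$.

\subsection{The Bochner formula}

\begin{thm}\label{boch}
For every $s\in\R$,
\[
3E(s)=\int_Mq(\varepsilon)\,.
\]
In particular, if $\lambda=0$ then $\sigma=0$.
\end{thm}

\begin{proof}
Put $\beta=\iota_\alpha\Phi$ and $a=A_\varepsilon\Phi$. Since $\Phi$ is parallel and
${\rm tr}\,S=0$,
\[
P_+:=d\beta=\sigma+a,\qquad P_-:=\delta(\alpha\wedge\Phi)=\sigma-a,\qquad
\dot\sigma=\delta(\dot\alpha\wedge\Phi)\,.
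\]
Thus $dP_+=0$, $\delta P_-=0$ and $\la P_+,\Phi\ra=0$. The last equality implies that
\begin{equation}\label{pt}
\la x\wedge P_+,\,y\wedge\Phi\ra=-\la P_+,\,y\wedge\iota_x\Phi\ra
\end{equation}
for all $1$-forms $x,y$.

For densities $F,F'$, write $F\approx F'$ if
\[
\Bigl|\int_W\chi(u)(F-F')\Bigr|\leq C\int_W|\chi'(u)|\,\bigl(|\sigma|+|\lambda|\bigr)h
\]
with $C$ independent of $R$. Let $\phi,\phi'$ be basic forms, one of them density valued, and let
$f$ be an invariant function. The horizontal differential of $\chi(u)$ is $\chi'(u)\alpha$. So
rules (I) and (II) give
\begin{align}
\int_W\chi\bigl(\la d\phi,\phi'\ra-\la\phi,\delta\phi'\ra\bigr)
&=-\int_W\chi'\la\alpha\wedge\phi,\phi'\ra\,,\label{r1}\\
\int_W\chi\,\dot f&=-\int_W\chi'hf\,.\label{r2}
\end{align}
In each use below, the integrand on the right either vanishes, because
$\alpha\wedge\alpha=0$, or contains one of the factors $\sigma$, $a$, $\varepsilon$. It is then an
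admissible error, since $\alpha$ is bounded.

Consider the densities
\begin{gather*}
I=h\la P_+,P_-\ra=h\bigl(|\sigma|^2-|a|^2\bigr),\qquad
J_1=\la\sigma,\dot\alpha\wedge\beta\ra,\qquad J_2=\la\sigma,\alpha\wedge\dot\beta\ra,\\
Y=\la a,\dot\alpha\wedge\beta\ra,\qquad Z=b_\varepsilon(\dot\alpha,\alpha).
\end{gather*}
By \eqref{r2} for $f=\la a,\alpha\wedge\beta\ra$, we have $\la a,\alpha\wedge\dot\beta\ra\approx-Y$.

We can integrate $I$ by parts in two ways. Using \eqref{r1} and \eqref{pt},
\begin{align*}
I&\approx\la d(hP_+),\alpha\wedge\Phi\ra=-\la P_+,\alpha\wedge\dot\beta\ra\approx-J_2+Y,\\
I&\approx\la\beta,\delta(hP_-)\ra=-\la\dot\alpha\wedge\beta,P_-\ra=-J_1+Y.
\end{align*}
In the same way,
\[
\la\dot\sigma,\alpha\wedge\beta\ra\approx\la\dot\alpha\wedge\Phi,\,d(\alpha\wedge\beta)\ra
=\la\dot\alpha\wedge\Phi,\,\varepsilon\wedge\beta-\alpha\wedge P_+\ra=Z+J_1+Y.
\]
Now we integrate by parts across the leaves. Equation \eqref{r2} for
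$f=\la\sigma,\alpha\wedge\beta\ra$ says that
\[
J_1+J_2+\la\dot\sigma,\alpha\wedge\beta\ra\approx0\,.
\]
These four relations together give
\begin{equation}\label{3I}
3I\approx4Y+Z\,.
\end{equation}

It remains to evaluate $Y$ and $Z$. By Lemma \ref{alg}(2) and \eqref{orth},
\[
Y=\la a,\,d(h\beta)-hP_+\ra\approx-h|a|^2 .
\]
By \eqref{r2} for $f=b_\varepsilon(\alpha,\alpha)$ and Lemma \ref{alg}(2),
\[
Z\approx\la L\varepsilon,\dot\alpha\wedge\alpha\ra=\la L\varepsilon,\,d(h\alpha)-h\varepsilon\ra
\approx-h\la L\varepsilon,\varepsilon\ra\,.
\]
In view of Lemma \ref{alg}(1), relation \eqref{3I} becomes $3h|\sigma|^2\approx h\,q(\varepsilon)$.
That is,
\begin{equation}\label{fin}
\Bigl|\int\chi(s)\Bigl(3E(s)-\int_Mq(\varepsilon)\Bigr)ds\Bigr|
\leq C\int|\chi'(s)|\bigl(E(s)^{1/2}+|\lambda|\bigr)ds\,.
\end{equation}

Suppose $\lambda=0$. Then $\varepsilon=0$. By \eqref{fin} and the Cauchy--Schwarz inequality,
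$\int\psi_R^2E\leq C\int(\psi_R')^2=O(1/R)$. So $E=0$.

Suppose $\lambda\neq0$. The time $\tau$ flow of $\xi$, combined with $s\mapsto s+\lambda\tau$,
preserves the graph of each leaf and the function $|\sigma|$. Hence $E$ is constant. The right
side of \eqref{fin} is bounded as $R\to\infty$, while $\int\chi\to\infty$. This proves the formula.
\end{proof}

\subsection{Flat circle bundles}\label{s4.3}

Let $X$ and $\Phi$ be as in case (B). A harmonic foliation of $X$ pulls back to one of
$X\times\R/\Z$ with $\lambda=0$. By Theorem \ref{boch}, its leaves satisfy
\begin{equation}\label{line}
(\nabla^2u_t)\,\Phi=0\,.
\end{equation}

Next let $\rho$ be an action of $\pi_1(X)$ on the circle, with real Euler class $e$. The associated
flat bundle is topologically a principal $\R/\Z$-bundle $M\to X$. Choose a connection $\eta$ whose
curvature is the harmonic representative of $\pm e$. The group $\pi_1(M)$ acts on $\R$ by the lifts
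of the elements $\rho(\gamma)$, and the class $z$ of the fiber acts as the unit translation.

Theorem \ref{exist} gives a harmonic foliation of $M$. The element $z$ acts on $\tM$ as the time
one flow of $\xi$, and it acts nontrivially on the set of leaves. Therefore $\lambda\neq0$. After
rescaling the leaves we may assume that $|\lambda|=1$. The holonomy then induces an action
$\rho'$ of $\pi_1(X)$ on the circle $\mathbb T=\R/\la z\ra$, and $\rho$ is semi-conjugate to it.

\section{Pluriharmonic foliations}

Let $X$ be a compact K\"ahler manifold of dimension $n\geq2$, with $\Phi=\omega$ and
$\Gamma=\pi_1(X)$. We consider two situations together:
\begin{itemize}
\item[(L)] $(u_t)$ is a harmonic foliation of $X$;
\item[(C)] $(u_t)$ is obtained from an action on the circle as in Section \ref{s4.3}, and
$\sigma=0$.
\end{itemize}
By \eqref{line} and Lemma \ref{alg}(3), in both situations the \emph{differences}
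$u_{t'}-u_t$ and the functions $h_t$ are pluriharmonic functions on $\tX$. In situation (L) the
leaves themselves are pluriharmonic. We normalize $d^c$ by $dd^c=\ii\partial\db$.

\begin{prop}\label{rank}
Any two differences $v,v'$ satisfy $\partial v\wedge\partial v'=0$.
\end{prop}

\begin{proof}
For almost every $t$, the form
\[
T=\ii\,h_t^{-1}\partial h_t\wedge\db h_t\wedge\omega^{n-2}=dd^c(h_t\log h_t)\wedge\omega^{n-2}
\]
is closed and semi-positive, and $|T|\leq Ch_t$. We integrate over the quotient $W_2$ of
$\tX\times\{t<t'\}$ by $\Gamma$ in situation (L), and by $\pi_1(M)$ in situation (C).

Put $v=u_{t'}-u_t$ and $h'=h_{t'}$. Put $G=\chi(u_t)e^{-v}$ in situation (L), and $G=e^{-v}$ in
situation (C). Since $dd^ch'=0$ and $T$ is closed of type $(n-1,n-1)$,
\[
h'\,dd^cG\wedge T=d\bigl((h'd^cG-G\,d^ch')\wedge T\bigr).
\]
All terms are integrable on $W_2$, because $h'dt'=dv$ and $|\nabla v|\leq Cv$. The proof of rule (I)
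gives $\int_{W_2}h'\,dd^cG\wedge T=0$.

In situation (C) this reads $\int_{W_2}h'e^{-v}\,dv\wedge d^cv\wedge T=0$. In situation (L),
\[
dd^cG=e^{-v}\bigl(\chi\,dv\wedge d^cv-\chi'(du\wedge d^cv+dv\wedge d^cu)
+\chi''du\wedge d^cu\bigr).
\]
The Cauchy--Schwarz inequality for $T$, Proposition \ref{bound} and \eqref{cut} then give
\[
\int_{W_2}\chi\,h'e^{-v}\,dv\wedge d^cv\wedge T=O(1/R)\,.
\]
In both situations we conclude that $\partial h_t\wedge\partial(u_{t'}-u_t)=0$ for almost all $t$
and all $t'>t$. Differentiating in $t'$ gives $\partial h_t\wedge\partial h_{t'}=0$ for almost all
pairs $(t,t')$. The proposition follows by integration.
\end{proof}

The next lemma is a factorization statement of a familiar kind.

\begin{lemma}\label{leaf}
Let $\mathcal V$ be a $\Gamma$-invariant real vector space of pluriharmonic functions on $\tX$.
Assume that $\mathcal V$ contains a non-constant positive function, and that
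$\partial f\wedge\partial f'=0$ for all $f,f'\in\mathcal V$. Then there are a hyperbolic Riemann
surface $\Sigma$, a homomorphism $r:\Gamma\to{\rm Aut}(\Sigma)$, and an equivariant holomorphic
surjection $p:\tX\to\Sigma$ with the following properties.
\begin{enumerate}
\item Every $f\in\mathcal V$ descends to a harmonic function on $\Sigma$.
\item An automorphism of $\Sigma$ that has a fixed point and preserves every $f\in\mathcal V$ is
the identity.
\item Either $r(\Gamma)$ is discrete and cocompact, or $\Sigma$ is the disc and $r(\Gamma)$ is dense
in $\PSL$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $f\in\mathcal V$, let $F_f$ be the holomorphic function with real part $f$ that is real at
$x_0$. The forms $\partial f$ define a holomorphic foliation of codimension one. It is regular
outside an invariant analytic set $Z$ of codimension at least two. Near a point outside $Z$ there
is a submersion $\zeta$ onto a disc such that $F_f=\varphi_f(\zeta)$ for all $f$.

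Consider germs of non-constant families $(\varphi_f)_{f\in\mathcal V}$ of holomorphic functions on
a common disc. Call such a germ \emph{reduced} if it does not factor through a ramified covering.
Every germ factors through a reduced one, which is unique up to a change of coordinate. Indeed,
choose the coordinate so that some $\varphi_{f_0}$ equals ${\rm const}+\zeta^k$, and take the
largest divisor $d$ of $k$ such that all $\varphi_f$ are functions of $\zeta^d$.

As in the classical construction of the Riemann surface of an analytic function, the reduced
germs modulo changes of coordinate form a one-dimensional complex manifold. It is Hausdorff by
the identity theorem. We get an open holomorphic map $p$ from $\tX\setminus Z$ to it. Let $\Sigma$
be the image.

The function $F_f\circ\gamma-F_{f\circ\gamma}$ is constant, so $\Gamma$ acts on $\Sigma$ and $p$ is
equivariant. The surface $\Sigma$ carries a non-constant positive harmonic function, so it is
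hyperbolic. Since $\tX\setminus Z$ is simply connected, $p$ lifts to the disc, and hence extends
across $Z$. This gives (1). An automorphism as in (2) preserves every $F_f$. So it preserves the
germs, and is the identity.

The group $r(\Gamma)$ acts cocompactly. Suppose it is not discrete. A hyperbolic Riemann surface
with non-discrete automorphism group is a disc, a punctured disc or an annulus, and cocompactness
leaves only the disc. The closure of $r(\Gamma)$ has a nonzero Lie algebra, normalized by
$r(\Gamma)$. If this is a proper subalgebra, then $r(\Gamma)$ preserves a point, a geodesic or a
boundary point. The first two cases contradict cocompactness.

In the third case, use the upper half-plane with the fixed point at infinity. Then
$d^c\log{\rm Im}\,p$ descends to $X$. Its differential is an exact, nonzero, semi-definite
$(1,1)$-form, which is impossible on a compact K\"ahler manifold. This proves (3).
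\end{proof}

In situation (L) we also need to control the leaves, and not only their differences.

\begin{prop}\label{theta}
In situation {\rm (L)}, suppose that some difference is not constant. Then there is a holomorphic
$1$-form $\vartheta$ on $X$ such that
$(\partial u_t-\vartheta)\wedge(\partial u_{t'}-\vartheta)=0$ for all $t,t'$.
\end{prop}

\begin{proof}
Apply Lemma \ref{leaf} to the span of the differences. The pull-back by $p$ of the hyperbolic
area form descends to a closed semi-positive $(1,1)$-form $\Theta$ on $X$.

Let $\kappa_R=\chi/\int\chi$, so that $\int\kappa_R=1$ and $\int|\kappa_R'|=O(1/R)$. The
$(1,0)$-form
\[
m_R=\int\kappa_R(u_t)\,h_t\,\partial u_t\,dt
\]
descends to $X$ and is bounded uniformly in $R$. Fix $t_0$. Since $\int\kappa_R(u_t)h_t\,dt=1$, we
have $(m_R-\partial u_{t_0})\wedge\partial p=0$. Differentiating the same identity gives
$\int\kappa_R(u_t)\,dh_t\,dt=O(1/R)$. Hence, on compact subsets of $\tX$,
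\[
dm_R=\int\kappa_R(u_t)\,dh_t\wedge\partial(u_t-u_{t_0})\,dt+O(1/R)\,.
\]
The integral is uniformly bounded, and at each point it is a multiple of
$\partial p\wedge\overline{\partial p}$.

Let $m$ be a weak-$*$ limit of the $m_R$. Then $(m-\partial u_{t_0})\wedge\partial p=0$. Also $dm$ is
a bounded exact $(1,1)$-form with $dm\wedge\Theta=0$. By the $\partial\db$-lemma for currents and
elliptic regularity, $dm=\db\partial g$ for a function $g$ of Sobolev class $W^{2,2}$. The closed
$(1,0)$-current $\vartheta=m-\partial g$ is a holomorphic $1$-form. By Stokes' theorem,
\[
\int_X\ii\,\partial g\wedge\overline{\partial g}\wedge\Theta\wedge\omega^{n-2}
=\pm\int_X\ii\,\overline g\,dm\wedge\Theta\wedge\omega^{n-2}=0\,.
\]
So $\partial g\wedge\partial p=0$ almost everywhere. It follows that
$(\partial u_t-\vartheta)\wedge\partial p=0$ for all $t$.
\end{proof}

\section{Actions of K\"ahler and Sasakian groups}

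\subsection{Proof of Theorem \ref{A}}\label{s6.1}

Let $\rho$ be an action without a global fixed point. By Theorem \ref{exist} it is semi-conjugate
to the holonomy $\rho'$ of a harmonic foliation $(u_t)$ of $X$.

Suppose first that all differences are constant. Then $u_t=u_0+t$, and $\rho'$ is an action by
translations. The form $du_0$ descends to a nonzero harmonic form on $X$, so $b_1(X)>0$.

Now suppose that some difference is not constant. Take $\vartheta$ as in Proposition
\ref{theta}. If $X$ is a curve, take $\vartheta=0$; Lemma \ref{leaf} holds in that case with the
same proof. Let $k$ be a real function on $\tX$ with $\partial k=\vartheta$, and put
$w_t=u_t-k$. Then $\ell(\gamma)=k-k\circ\gamma^{-1}$ defines a homomorphism $\ell:\Gamma\to\R$, and
\begin{equation}\label{w}
w_t\circ\gamma^{-1}=w_{\rho'(\gamma)t}+\ell(\gamma)\,.
\end{equation}
Apply Lemma \ref{leaf} to the span of the $w_t$ and the constants. The $w_t$ become functions on
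$\Sigma$ whose graphs partition $\Sigma\times\R$. This family is closed under locally uniform
limits. We make one observation about it.
\begin{itemize}
\item[$(*)$] An automorphism $g$ of $\Sigma$ that permutes the $w_t$ and fixes a point $y$ is the
identity.
\end{itemize}
Indeed, $w_t\circ g$ and $w_t$ belong to the family and agree at $y$. So they coincide, and Lemma
\ref{leaf}(2) applies.

If $r(\Gamma)$ were dense in $\PSL$, so would be the image of the commutator subgroup of $\Gamma$.
That subgroup permutes the $w_t$ by \eqref{w}. Then all of $\PSL$ would permute them, contradicting
$(*)$. Hence $r(\Gamma)$ is discrete and cocompact.

For $\gamma\in\ker r$, equation \eqref{w} gives $u_{\rho'(\gamma)t}=u_t-\ell(\gamma)$. So
$\rho'(\gamma)$ is a translation, and it commutes with $\rho'(\Gamma)$. If $\ell(\ker r)$ were dense
in $\R$, then $u_0+s$ would be a leaf for every $s$, and all differences would be constant. So
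$\ell(\ker r)$ is cyclic, and $\rho'$ comes from a curve.

Assume in addition that $b_1(X)=0$. Then $\ell=0$, and by $(*)$ the group $r(\Gamma)$ acts freely on
$\Sigma$. So $X$ maps holomorphically onto the compact Riemann surface $\Sigma/r(\Gamma)$, which has
genus at least two. This contradicts $b_1(X)=0$.

Finally, a nontrivial action on $\R$ restricts to an action without a global fixed point on any
component of the complement of its fixed set. So it forces $b_1(X)>0$. Conversely, if $b_1(X)>0$,
then $\Gamma$ acts nontrivially by translations.\qed

\subsection{Bogomolov inequality: proof of Theorem \ref{B}}\label{s6.2}

We use the notation of Section \ref{s4.3}, so that $\varepsilon$ is the harmonic representative
of $\pm e$. Theorem \ref{boch} and Lemma \ref{alg}(3) give
\[
\frac1{(n-2)!}\int_Xe^2\wedge\omega^{n-2}
=3E(s)+3\int_X|\varepsilon^{2,0}+\varepsilon^{0,2}|^2
\]
for every $s$. This proves the inequality. If equality holds, then $\sigma=0$, and we are in
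situation (C).

For $x\in\tX$, the measure $h_t(x)\,dt$ induces a probability measure $\nu_x$ on $\mathbb T$. It has
full support and no atoms, and $\rho'(\gamma)_*\nu_x=\nu_{\gamma x}$. If all differences are
constant, then $\nu_x$ is independent of $x$. In that case $\rho'$ is conjugate to an action by
rotations.

Otherwise, apply Lemma \ref{leaf} to the span of the differences. The measures then depend only on
$y=p(x)\in\Sigma$. Define
\[
\widehat G=\{(g,\phi)\in{\rm Aut}(\Sigma)\times{\rm Homeo}^+(\mathbb T):
\phi_*\nu_y=\nu_{gy}\ \text{for all }y\in\Sigma\}\,.
\]
This is a closed subgroup, and it contains the image of $(r,\rho')$. Its projection to
${\rm Aut}(\Sigma)$ is proper, because $\phi$ is an isometry from $(\mathbb T,\nu_y)$ to
$(\mathbb T,\nu_{gy})$.

The kernel of this projection is a closed group of rotations. It is not the whole rotation group,
since the $\nu_y$ would then all be equal. So it is finite and cyclic. It is central, because
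conjugation preserves rotation numbers.

If $r(\Gamma)$ is discrete, this shows that $\rho'$ comes from a curve. If not, the projection maps
$\widehat G$ onto $\PSL$, by properness and Lemma \ref{leaf}(3). This is case (3).\qed

\subsection{Proof of Theorem \ref{C}}\label{s6.3}

Part (1) follows from Theorem \ref{reeb}, Theorem \ref{boch} and Lemma \ref{alg}(3). More
precisely, if $\dim M=2n+1$, then
\[
3E(s)=n(n-1)\,\lambda^2\,{\rm vol}(M)\,.
\]

For (2), let $z\in\pi_1(M)$ be the class of a generic Reeb orbit. It is central. We first check
that $\pi_1(M)/\la z\ra$ is a K\"ahler group.

The cone over $M$, with its vertex $0$ added, is an affine variety $Y$ of dimension $n+1$, with a
$\C^*$-action of positive weights \cite{BG}. Let $\C^*$ act on $\C^3$ with weight one, and put
\[
U=\bigl((Y\setminus0)\times(\C^3\setminus0)\bigr)/\C^* .
\]
This variety is smooth, and $\pi_1(U)=\pi_1(M)/\la z\ra$. Its complement in the projective variety
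$((Y\times\C^3)\setminus0)/\C^*$ has codimension at least three, as $n\geq2$. So a general linear
section of $U$ of dimension two is a smooth projective surface. It has the same fundamental group
as $U$, by the Lefschetz theorem of \cite[Part II, \S5.1]{GM}.

Now suppose that $z$ has a fixed point in an action without a global fixed point. Then
$\pi_1(M)/\la z\ra$ acts nontrivially on the fixed set of $z$, preserving its order. So it has a
nontrivial left-orderable quotient, and therefore acts nontrivially on $\R$. By Theorem \ref{A},
$b_1(M)>0$.\qed

Unlike harmonic metrics, harmonic foliations need not be basic. The unit vertical tangent bundle
of a Kodaira fibration is Sasakian, and the action mentioned after Theorem \ref{B} gives a
harmonic foliation of it with $\lambda\neq0$.

\section{Lattices in ${\rm Sp}(n,1)$ and $F_4^{-20}$}\label{s7}

We now prove Theorem \ref{D}. A finite group acts trivially on $\R$, so we may replace $\Gamma$ by
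a torsion-free subgroup of finite index. Let $X$ be the corresponding compact quotient of the
quaternionic or the octonionic hyperbolic space.

The holonomy of $X$ is irreducible. It preserves a form $\Phi$, of degree four in the quaternionic
case and of degree eight in the octonionic case. The stabilizer of $\Phi$ in the general linear
group is compact (see \cite{Co2}). So no nonzero symmetric matrix $S$ satisfies $S\Phi=0$.

Let $(u_t)$ be a harmonic foliation of $X$. By \eqref{line}, $\nabla^2u_t=0$. By irreducibility,
$du_t=0$ for all $t$, which is a contradiction. So $X$ has no harmonic foliation. By Theorem
\ref{exist}, every action of $\Gamma$ on $\R$ has a global fixed point. Applying this to the
components of the complement of the fixed set, we find that every action on $\R$ is trivial.

For the circle we need one more fact.

\begin{lemma}\label{qk}
In the quaternionic case, every harmonic $2$-form $\varepsilon$ on $X$ satisfies
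$q(\varepsilon)\leq-24(n-1)|\varepsilon|^2$.
\end{lemma}

\begin{proof}
Locally $\Phi=\omega_1^2+\omega_2^2+\omega_3^2$, where the $\omega_a$ are the K\"ahler forms of a
quaternionic triple $J_a$. For any $2$-form $\varepsilon$,
\begin{equation}\label{qc}
\varepsilon\ctr\omega_a^2=2\la\varepsilon,\omega_a\ra\,\omega_a-2\,\varepsilon(J_a\cdot,J_a\cdot)\,.
\end{equation}
This gives $\omega_a\ctr\Phi=(4n+2)\omega_a$ and $|\Phi|^2=12n(2n+1)$. Taking the trace in
\eqref{iso}, we get $c=12(2n+1)$.

Now let $\varepsilon$ be harmonic. Its component $\sum f_a\omega_a$ in the span of the $\omega_a$ is
harmonic too \cite{Ch}. At a given point, choose the triple with $\nabla J_a=0$ there, and put
$x_a=df_a$. Then
\[
\sum x_a\wedge\omega_a=0,\qquad\sum J_ax_a=0\,.
\]
Contracting the first equation with $\omega_1$ gives $(2n-1)x_1\pm J_1(J_2x_2+J_3x_3)=0$. With the
second equation this becomes $(2n-1\pm1)x_1=0$. As $n\geq2$, we get $x_1=0$, and likewise
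$x_2=x_3=0$. So this component is parallel, and hence zero.

By \eqref{qc} we now have $|\varepsilon\ctr\Phi|\leq6|\varepsilon|$. Therefore
$q(\varepsilon)\leq(36-c)|\varepsilon|^2=-24(n-1)|\varepsilon|^2$.
\end{proof}

Let $\rho$ be an action of $\Gamma$ on the circle. In the quaternionic case, Section \ref{s4.3},
Theorem \ref{boch} and Lemma \ref{qk} show that its real Euler class vanishes. In the octonionic
case the same is true because $H^2(X,\R)=0$. This follows from Matsushima's formula and the
vanishing theorem of \cite[\S8]{VZ}, by which the cohomology of $X$ in degrees less than four is
that of the compact dual.

So the integral Euler class of $\rho$ is torsion, and it vanishes on a subgroup of finite index.
On that subgroup, $\rho$ lifts to an action on $\R$, which is trivial by the first part of the
proof. Hence $\rho$ has finite image. This completes the proof of Theorem \ref{D}.

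\end{document}
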